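\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
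\newcommand{\bt}{\mathbf{t}}
\newcommand{\tG}{\widetilde{\Gamma}}

\begin{document}
\title{All non-elementary Fuchsian groups give free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the von Neumann algebra of every non-elementary Fuchsian group $\Gamma$, twisted by any scalar $2$-cocycle, is a free group factor. This settles the problem of de la Harpe and Voiculescu, whose torsion-free case was recently solved by Shlyakhtenko. The new cases include all cocompact triangle groups. For cocompact $\Gamma$, we use non-crossing strings in the punctured hyperbolic plane to identify $L(\Gamma)*L(\Z)$ with an interpolated free group factor. We then cut a free circular element into the edges of a weighted graph and absorb these edges into $L(\Gamma)$ one at a time.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
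\section{Introduction}

Using Voiculescu's free probability, Dykema \cite{Dyk94} and R\u{a}dulescu \cite{Rad94} placed the free group factors in a continuous family $L(\F_s)$, $1<s\leq\infty$. They showed that $L(\F_s)*L(\F_{s'})\cong L(\F_{s+s'})$, that the family is closed under amplification, and that its members are either all isomorphic or pairwise non-isomorphic. Dykema \cite{Dyk93} proved that $L(\Gamma)$ belongs to this family whenever $\Gamma$ is a non-amenable free product of at most countably many cyclic groups.

A Fuchsian group, i.e., a discrete subgroup of $\PSL_2(\R)$, is a free product of cyclic groups unless it is cocompact. The cocompact groups are one-ended, so they do not split as free products at all. De la Harpe and Voiculescu \cite{HV95} conjectured that the von Neumann algebra does not see this difference.

\begin{quest}\label{quest:HV}
Let $\Gamma\subset\PSL_2(\R)$ be a lattice with Euler characteristic $\chi(\Gamma)$. Is $L(\Gamma)$ isomorphic to $L(\F_{1-\chi(\Gamma)})$?
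\end{quest}

Shlyakhtenko \cite{Shl26} recently gave a positive answer for torsion-free $\Gamma$. A surface group is an amalgam of two free groups over an infinite cyclic subgroup, and he showed that the corresponding amalgamated free product of von Neumann algebras is a free group factor. For a general cocompact group with torsion, he deduced that $L(\Gamma)$ lies between two interpolated free group factors with finite index. This does not identify $L(\Gamma)$, since it is not known whether free group factors are closed under passing to finite index subfactors. Nor can one always use an amalgam: the cocompact triangle groups, such as
$$
\langle x,y\mid x^2=y^3=(xy)^7=1\rangle,
$$
fix a point whenever they act on a tree \cite{Ser80}. Also recently, OpenAI \cite{Ope26} proved that all the $L(\F_s)$ are isomorphic. What remains of Question \ref{quest:HV} is therefore whether $L(\Gamma)$ is a free group factor at all.

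In this paper we answer the question for every $\Gamma$. We also allow a twist by a $2$-cocycle $\sigma\in Z^2(\Gamma,\T)$, and we write $L_\sigma(\Gamma)$ for the twisted group von Neumann algebra.

\begin{thm}\label{thm:Main}
Let $\Gamma$ be a non-elementary Fuchsian group and let $\sigma\in Z^2(\Gamma,\T)$. Then $L_\sigma(\Gamma)\cong L(\F_s)$ for every $1<s\leq\infty$.
\end{thm}

\begin{rem}
Our proof does not use the results of \cite{Shl26} or \cite{Ope26}. It recovers the surface group case and the isomorphism of the free group factors along the way, and we claim no credit for those two statements.
\end{rem}

Parts of our argument resemble the work of Brothier, Hartglass and Penneys \cite{BHP12} on rigid $C^*$-tensor categories, which builds on the construction of Guionnet, Jones and Shlyakhtenko \cite{GJS10}. There, a trace defined by non-crossing strings produces free generators. The factor is then identified by cutting these generators with the vertex projections of a weighted graph and treating one edge at a time. We borrow this picture of vertices and edges in Section \ref{sec:Absorb}. For a cocompact group $\Gamma$, the argument has three parts.
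\begin{enumerate}[(1)]
\item
In Section \ref{sec:Transport}, we give a criterion for a path of traces to generate a single von Neumann algebra. The vector fields we need are not known to be Lipschitz, but they have polynomial approximations with error $O(2^{-R/2})$ and Lipschitz constant $O(R)$.
\item
In Section \ref{sec:Strings}, we puncture the hyperbolic plane along a $\Gamma$-orbit and attach an operator to each string ending at a puncture, so that non-crossing strings give free operators. Changing the holonomy around the punctures gives a path of traces, and we obtain
$$
L_\sigma(\Gamma)*L(\Z)\cong L(\tG),
$$
where $\tG$ is a free product of cyclic groups.
\item
In Section \ref{sec:Absorb}, we show $L_\sigma(\Gamma)\cong L_\sigma(\Gamma)*L(\F_2)$. We cut a circular generator of $L(\F_2)$ into $n^2$ edges and rotate each edge, approximately, into $L_\sigma(\Gamma)$.
\end{enumerate}
Torsion causes no difficulty in any of these steps, because we work equivariantly in the plane and never cut the quotient orbifold.

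Several other ideas are borrowed. Trace-preserving vector fields were studied by Voiculescu \cite{Voi02}, and isomorphisms by free transport go back to \cite{GS14}; see \cite{DGS21} for transport along a path. The bases in Section \ref{sec:Strings} are those of Cohen and Lyndon \cite{CL63}, and Lemma \ref{lem:Frames} is a version of the braid invariance used to construct planar master fields \cite{CDG17}. Derivations coming from $\ell^2$-cocycles are used as in \cite{Pet09}, and Lemma \ref{lem:Errors} is in the spirit of Popa's local quantization \cite{Pop94}. To our understanding, the strategy of absorbing a free generator through small perturbations which have a large effect on one long word is that of \cite{Ope26}.

Twisted factors occur in R\u{a}dulescu's equivariant Berezin quantization \cite{Rad98}. For a lattice $\Gamma$ and a real weight $s>1$, the commutant of $\Gamma$ in the projective discrete series representation of weight $s$ is a finite amplification of a twisted group factor of $\Gamma$. Theorem \ref{thm:Main} identifies all of these algebras.

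\begin{cor}
For every lattice $\Gamma\subset\PSL_2(\R)$ and every real weight $s>1$, this commutant is isomorphic to $L(\F_\infty)$.
\end{cor}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transport along a path of traces}\label{sec:Transport}

\begin{nota}
Each von Neumann algebra comes with a faithful normal tracial state $\tau$, and all embeddings and automorphisms preserve it. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for the $L^p$-norm, and $\dist$ refers to $\|\cdot\|_2$. The norm of a finite list of operators is the largest norm of an entry.
\end{nota}

\subsection{Tuples and vector fields}

\begin{defn}
Fix $d$. A \underline{tuple} is a list $\bx=(u_1,\dots,u_d,c)$ in a tracial von Neumann algebra, where the $u_l$ are unitaries and $\|c\|\leq 5$. A \underline{tangent vector} at $\bx$ is a list
$$
\xi=(ih_1u_1,\dots,ih_du_d,q)\quad\text{with } h_l=h_l^*.
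$$
A \underline{polynomial} is a noncommutative $*$-polynomial $P$ in $d+1$ variables, and $dP(\bx)[\xi]$ is its derivative at $\bx$ in the direction $\xi$. We regard words $g\in\F_d$ as monomials in the $u_l$ and $u_l^*$. For $B=\sum B(g)g\in\R\F_d$, we set $B\cdot y=\sum B(g)\,gyg^*$.
\end{defn}

\begin{defn}\label{defn:Field}
Fix self-adjoint polynomials $X,Y_1,\dots,Y_d$, a polynomial $q$, elements $B_1,\dots,B_d\in\R\F_d$, and a convex combination $K\in\R\F_d$ of words. A family of tuples is \underline{tame} if there is a $b>0$ such that each of its members satisfies
$$
\|c\|\leq 4\quad\text{and}\quad \|K^n\cdot X(\bx)\|\leq b\,2^{-n/2}\text{ for all }n\geq0.
$$
On a tame family, the \underline{field} given by these data is $W(\bx)=(ih_1u_1,\dots,ih_du_d,q(\bx))$, where
$$
h_l=Y_l(\bx)+B_l\cdot\sum_{n\geq 0}K^n\cdot X(\bx).
$$
\end{defn}

\begin{lem}\label{lem:Cutoff}
The field $W$ extends from a tame family to all tuples, compatibly with embeddings. Moreover, there are a constant $C$ and tangent vector fields $W_R$, $R=1,2,\dots$, given by polynomials, such that for all tuples $\bx,\bx'$ in a common algebra,
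\begin{gather*}
\|W_R(\bx)\|\leq C,\qquad \|W_R(\bx)-W(\bx)\|_2\leq C2^{-R/2},\\
\|W_R(\bx)-W_R(\bx')\|_2\leq CR\,\|\bx-\bx'\|_2.
\end{gather*}
\end{lem}

\begin{proof}
Enlarge $b$ so that $\|X(\bx)\|\leq b$ for all tuples. Let $b_n=b\,2^{-n/2}$ and $\chi_n(s)=\max(-b_n,\min(b_n,s))$. For any tuple, set
$$
y_0=\chi_0(X(\bx)),\qquad y_n=\chi_n(K\cdot y_{n-1}),\qquad G=\sum_{n\geq0} y_n.
$$
On the tame family we have $y_n=K^n\cdot X(\bx)$, so $h_l=Y_l+B_l\cdot G$ defines an extension of $W$.

Using Bernstein polynomials, choose real polynomials $\chi_{n,R}$ which on $[-b,b]$ are $1$-Lipschitz, bounded by $b_n$, and within $4^{-R}$ of $\chi_n$. Define $y_{n,R}$ by the same recursion with $\chi_{n,R}$ in place of $\chi_n$, and define $W_R$ using $G_R=\sum_{n<R}y_{n,R}$ in place of $G$. Then $\|G_R\|\leq\sum b_n$.

The map $y\mapsto K\cdot y$ is a contraction for $\|\cdot\|_2$, and so is functional calculus by a $1$-Lipschitz function. Hence $\|y_{n,R}-y_n\|_2\leq(n+1)4^{-R}$, which gives the second estimate. Since $\|y_{n-1,R}\|\leq b_{n-1}$, we also have
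$$
\|y_{n,R}(\bx)-y_{n,R}(\bx')\|_2\leq\|y_{n-1,R}(\bx)-y_{n-1,R}(\bx')\|_2+C'b_{n-1}\|\bx-\bx'\|_2,
$$
where $C'$ depends only on $K$. As $\sum b_n<\infty$, the $y_{n,R}$ have a common Lipschitz constant. The third estimate follows.
\end{proof}

\subsection{The transport theorem}

\begin{thm}\label{thm:Transport}
Let $(\bx_t)_{t\in[0,1]}$ be a tame family, where $\bx_t$ generates $(M_t,\tau_t)$. Suppose that for every polynomial $P$,
\begin{equation}\label{eqn:Continuity}
\frac{d}{dt}\tau_t(P(\bx_t))=\tau_t\big(dP(\bx_t)[W(\bx_t)]\big).
\end{equation}
Then there is an $s_0>0$ such that for $0\leq s\leq s_0$ and $t+s\leq1$, there are isomorphisms $\theta_{t,s}\colon M_{t+s}\to M_t$ satisfying
\begin{equation}\label{eqn:Integral}
\theta_{t,s}(P(\bx_{t+s}))=P(\bx_t)+\int_0^s\theta_{t,r}\big(dP(\bx_{t+r})[W(\bx_{t+r})]\big)\,dr.
\end{equation}
In particular, $M_0\cong M_1$.
\end{thm}

\begin{proof}
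Let $s_0=1/(8C)$, and let $\Phi^R_s$ be the flow of the polynomial field $W_R$. It preserves unitarity of the first $d$ entries, and for $|s|\leq s_0$ it moves $c$ by at most $1/8$ in norm. Thus it is defined for $|s|\leq s_0$ on all tuples with $\|c\|\leq 9/2$. By Gronwall's inequality, $\Phi^R_s$ is $e^{R/8}$-Lipschitz for $\|\cdot\|_2$, and
$$
\|\Phi^R_s(\bx)-\Phi^{R'}_s(\bx)\|_2\leq e^{R/8}2^{-R/2}\quad\text{for }R'\geq R.
$$
Hence $\Phi_s^R(\bx)$ converges to a tuple $\Phi_s(\bx)$ in $W^*(\bx)$. If $\|c\|\leq4$, then
$$
\|\Phi^R_{-s}(\Phi_s(\bx))-\bx\|_2\leq e^{R/8}\|\Phi_s(\bx)-\Phi_s^R(\bx)\|_2\leq e^{R/4}2^{-R/2}\longrightarrow0.
$$
So $\Phi_s(\bx_t)$ generates $M_t$.

We claim that $\Phi_s(\bx_t)$ has the same $*$-moments as $\bx_{t+s}$. Consider the Banach $*$-algebra of bounded families $(f_t,f'_t)_{t\in[0,1]}$ with $f_t,f'_t\in M_t$, with product $(f,f')(g,g')=(fg,f'g+fg')$ and norm $\sup\|f_t\|+\sup\|f'_t\|$. Let $\cB$ be the closure of the $*$-subalgebra of families
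$$
\big(P(\bx_t),\,dP(\bx_t)[W(\bx_t)]\big)_{t}.
$$
By \eqref{eqn:Continuity} and uniform convergence, $\frac{d}{dt}\tau_t(f_t)=\tau_t(f'_t)$ for every element of $\cB$.

Fix $R$ and solve the differential equation of $W_R$ in $\cB^{d+1}$, starting from $(\bx_t,W(\bx_t))_t$. The first component of the solution is $\Phi^R_s(\bx_t)$. The second solves the linearized equation, so it equals $d\Phi^R_s(\bx_t)[W(\bx_t)]$. Both stay bounded uniformly in $t$, so the solution exists in $\cB^{d+1}$ for $|s|\leq s_0$. Set $F(t,s)=\tau_t(P(\Phi_s^R(\bx_t)))$. Then $\partial_tF$ exists and $\partial_sF$ is jointly continuous, so $F$ is differentiable. Since $W_R(\Phi_s^R(\bx))=d\Phi_s^R(\bx)[W_R(\bx)]$, we have
$$
(\partial_t-\partial_s)F(t,s)=\tau_t\Big(dP(\Phi_s^R(\bx_t))\Big[d\Phi^R_s(\bx_t)\big[W(\bx_t)-W_R(\bx_t)\big]\Big]\Big).
$$
The vector $W(\bx_t)-W_R(\bx_t)$ is the velocity of a curve of tuples, so the Lipschitz bound for $\Phi_s^R$ applies to it. The right hand side is therefore at most $C_Pe^{R/8}2^{-R/2}$ in absolute value, with $C_P$ independent of $R$. Integrating from $(t,s)$ to $(t+s,0)$ and letting $R\to\infty$ proves the claim.

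Define $\theta_{t,s}$ by $\bx_{t+s}\mapsto\Phi_s(\bx_t)$. Equation \eqref{eqn:Integral} is the limit of the corresponding identity for $\Phi^R$ and $W_R$, because $W(\Phi_r(\bx_t))=\theta_{t,r}(W(\bx_{t+r}))$.
\end{proof}

\begin{cor}\label{cor:Flow}
Let $\bx$ be a tame tuple generating $M$, and write $\delta(P)=dP(\bx)[W(\bx)]$. If $\tau\circ\delta=0$, then there are automorphisms $(\theta_s)_{s\geq0}$ of $M$ such that
$$
\theta_s(P(\bx))=P(\bx)+\int_0^s\theta_r(\delta(P))\,dr.
$$
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:Transport} to the constant family, taking $s_0\leq1$. Set $\theta_{ks_0+s}=\theta_{0,s_0}^k\circ\theta_{0,s}$ for integers $k\geq0$ and $0\leq s<s_0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-crossing strings in the hyperbolic plane}\label{sec:Strings}

\begin{assumption}
Until the proof of Theorem \ref{thm:Main}, $\Gamma$ is a cocompact Fuchsian group acting on the hyperbolic plane $\bH$, with signature $(g;m_1,\dots,m_k)$. We set $Q=L_\sigma(\Gamma)$ and denote its canonical unitaries by $v_\gamma$, with $v_1=1$.
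\end{assumption}

\subsection{A tree and a set of punctures}\label{sec:Tree}

Taking high powers of two hyperbolic elements with no common fixed point, we obtain Schottky generators $g_1,g_2\in\Gamma$. This means there are four closed half-planes $H_j^\pm$, with disjoint closures in $\bH\cup\partial\bH$, such that $g_j$ maps the complement of $H_j^-$ onto the interior of $H_j^+$. The group $\Lambda=\langle g_1,g_2\rangle$ is free, and the closed convex region $\Pi$ between the four half-planes is a fundamental domain for it.

Choose $\nu$ in the interior of $\Pi$ with trivial stabilizer in $\Gamma$, and choose $n_j\in\partial H_j^-$. For $j=1,2$, let $\alpha_j$ be the path $[\nu,g_jn_j]\cup[g_jn_j,g_j\nu]$. Then $\cT=\Lambda(\alpha_1\cup\alpha_2)$ is a properly embedded copy of the Cayley tree of $\Lambda$, and it meets $\Pi$ in four segments starting at $\nu$. Different $\Gamma$-translates of $\cT$ may cross each other.

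Since $\Gamma\cT$ is a locally finite union of segments, there is a small solid geodesic triangle with vertices $\nu,o,z$ which meets $\Gamma\cT$ only at $\nu$ and is disjoint from its other $\Gamma$-translates. We use $o$ as a base point, we call the points of $\Gamma z$ \underline{punctures}, and we set $\alpha_0=[z,\nu]$.

\begin{defn}
Let $\tG$ be the group of homotopy classes of paths in $\bH\setminus\Gamma z$ from $o$ to a point of $\Gamma o$. For $k\in\tG$, we write $\overline{k}\in\Gamma$ for the element such that $k$ ends at $\overline{k}o$. The product $kk'$ is $k$ followed by the $\overline{k}$-translate of $k'$. The kernel of $k\mapsto\overline{k}$ is $N=\pi_1(\bH\setminus\Gamma z,o)$. Let $r\in N$ be the loop which follows $[o,z]$, circles $z$ counterclockwise, and returns.
\end{defn}

The group $\tG$ is the fundamental group of the orbifold $\bH/\Gamma$ with one regular point removed, so
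\begin{equation}\label{eqn:Punctured}
\tG\cong\F_{2g}*\Z/m_1*\cdots*\Z/m_k.
\end{equation}
We lift $\Lambda$ to a subgroup of $\tG$ by sending $g_j$ to $[o,\nu]\cup\alpha_j\cup g_j[\nu,o]$.

\begin{defn}
The \underline{string} of $k\in\tG$ is the path $k$ followed by $\overline{k}[o,z]$. Thus $krk^{-1}$ follows this string, circles the puncture $\overline{k}z$, and returns. A \underline{frame} is a family $(k_\gamma)_{\gamma\in\Gamma}$ in $\tG$ with $\overline{k_\gamma}=\gamma$ such that the elements $k_\gamma rk_\gamma^{-1}$ form a free basis of $N$. A finite subset of $\tG$ is \underline{non-crossing} if its strings are homotopic to simple arcs which meet only at $o$.
\end{defn}

Every non-crossing set is contained in a frame. Indeed, a thin neighborhood of the arcs is a disc, and the corresponding loops form a basis for the fundamental group of this disc with its punctures removed. Now exhaust $\bH$ by discs, adding one puncture and one basis element at a time. In particular, frames exist. Note also that multiplying a frame on the left by an element of $\tG$ gives a frame, after reindexing.

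\subsection{The algebras $M_t$}

Let $\cN$ be generated by free self-adjoint elements $(S_\gamma)_{\gamma\in\Gamma}$, each uniformly distributed on $[-\pi,\pi]$. Fix a frame $(k_\gamma)$ with $k_1=1$, and set $r_\gamma=k_\gamma rk_\gamma^{-1}$. For $\bt=(t_\gamma)\in\R^\Gamma$, define a homomorphism $\rho_\bt\colon N\to U(\cN)$, and an operator for each string, by
$$
\rho_\bt(r_\gamma)=e^{it_\gamma S_\gamma},\qquad S_\bt(nk_\gamma)=\rho_\bt(n)S_\gamma\rho_\bt(n)^*\quad(n\in N).
$$
For all $k\in\tG$, we have $\rho_\bt(krk^{-1})=\exp(it_{\overline{k}}S_\bt(k))$, and hence $S_\bt(kr)=S_\bt(k)$. So the winding of a string around its own endpoint is irrelevant.

\begin{lem}\label{lem:Frames}
For every frame $(k'_\gamma)$, the elements $S_\bt(k'_\gamma)$ are free and generate $\cN$. In particular, non-crossing strings give free operators.
\end{lem}

\begin{proof}
The algebra they generate contains $\rho_\bt(N)$, and hence every $S_\gamma$.

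Write $k'_\gamma=n_\gamma k_\gamma$. Given a finite $F\subset\Gamma$, choose a finite $F'\supset F$ such that $n_\gamma$ lies in $N'=\langle r_\beta:\beta\in F'\rangle$ for all $\gamma\in F$. Let $n\mapsto n'$ be the retraction $N\to N'$ which kills the other $r_\beta$. The elements $n'_\gamma r_\gamma (n'_\gamma)^{-1}$ for $\gamma\in F'$ generate $N'$, so they form a basis of $N'$.

An automorphism of a finitely generated free group which sends each basis element to a conjugate of itself is a product of automorphisms which conjugate one basis element by another, or by its inverse, and fix the rest \cite{Hum85,McC86}. So the new basis is obtained from $(r_\gamma)_{\gamma\in F'}$ by finitely many such moves. On the associated operators, a move replaces one member $S'_\gamma$ of a free family by $e^{\pm it_\beta S'_\beta}S'_\gamma e^{\mp it_\beta S'_\beta}$, where $S'_\beta$ is another member. This preserves freeness. Since $n'_\gamma=n_\gamma$ for $\gamma\in F$, the elements $S_\bt(k'_\gamma)$ for $\gamma\in F$ are free.
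\end{proof}

Now suppose all $t_\gamma$ are equal to $t\in[0,1]$, and write $\rho_t$ and $S_t$. By Lemma \ref{lem:Frames}, each $g\in\tG$ defines an automorphism $\beta_g$ of $\cN$ by $\beta_g(S_\gamma)=S_t(gk_\gamma)$. Checking on the $r_\gamma$, we see that $\beta_g(\rho_t(n))=\rho_t(gng^{-1})$. It follows that $\beta_g(S_t(k))=S_t(gk)$ for all $k$. Thus $\beta$ is an action of $\tG$, and $\beta_n=\Ad\rho_t(n)$ for $n\in N$.

The automorphisms $\beta_{k_\gamma}$ and the unitaries $\rho_t(k_\gamma k_{\gamma'}k_{\gamma\gamma'}^{-1})$ therefore form a cocycle action of $\Gamma$ on $\cN$. Its crossed product contains a unitary representation $\pi_t$ of $\tG$ which extends $\rho_t$ and implements $\beta$, with $\pi_t(g)\perp\cN$ for $g\notin N$.

By \eqref{eqn:Punctured}, we may rescale the images of the cyclic generators to get a homomorphism $\tilde v\colon\tG\to U(Q)$ with $\tilde v(g)\in\T v_{\overline{g}}$.

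\begin{defn}
Fix generators $a_1,\dots,a_d$ of $\tG$. Let $M_t$ be the von Neumann algebra generated by the tuple
$$
\bx_t=\big(\pi_t(a_1)\otimes\tilde v(a_1),\dots,\pi_t(a_d)\otimes\tilde v(a_d),\,S\big),\qquad S=S_1\otimes1.
$$
Here $S_1$ is the free generator indexed by $1\in\Gamma$. Elements of $\tG$ act by conjugation as in Section \ref{sec:Transport}, and $k\cdot S=S_t(k)\otimes1$.
\end{defn}

\begin{lem}\label{lem:Endpoints}
$M_0\cong Q*L(\Z)$ and $M_1\cong L(\tG)$.
\end{lem}

\begin{proof}
When $t=0$, the representation $\pi_0$ factors through $\Gamma$ and permutes the $S_\gamma$. The unitaries $\pi_0(\gamma)\otimes v_\gamma$ generate a copy of $Q$. Take an alternating product of such unitaries with $\gamma\neq1$ and at least one centered function of $S$, and move the unitaries to the right. What remains on the left is a product of centered functions of the $S_\gamma$ with distinct consecutive indices. So the trace vanishes, and $S$ is free from $Q$.

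When $t=1$, the $e^{iS_\gamma}$ are free Haar unitaries, so $\pi_1(g)\otimes\tilde v(g)$ has trace zero for all $g\neq1$. These unitaries generate $M_1$, since $S$ is a Borel function of the one with $g=r$.
\end{proof}

\subsection{Differentiating the trace}\label{sec:Derivative}

Represent each $a_l$ by a polygonal path $p_l$ in $\bH\setminus\Gamma z$ which is in general position with respect to the $\Gamma$-translates of $\alpha_0,\alpha_1,\alpha_2$. To a crossing $y$ of $p_l$ with $\gamma\alpha_j$, we attach the sign $\epsilon(y)=1$ if $p_l$ crosses from right to left, and $\epsilon(y)=-1$ otherwise. We also attach the element $k(y)\in\tG$ which follows $p_l$ to $y$, then $\gamma\alpha_j$ to $\gamma\nu$, and then $\gamma[\nu,o]$. Define the finite sums
$$
I_{l,j}=\sum_{\gamma\in\Gamma}\ \sum_{y\in p_l\cap\gamma\alpha_j}\epsilon(y)\,k(y),\qquad B_l=\tfrac12(I_{l,1}+I_{l,2}),\qquad K=\tfrac12(g_1^{-1}+g_2^{-1})
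$$
in $\R\tG$. After writing group elements as words in the $a_l$, we get a field $W$ as in Definition \ref{defn:Field}, with $q=0$ and
$$
h_l=I_{l,0}\cdot S+B_l\cdot\sum_{n\geq0}K^n\cdot S.
$$

\begin{lem}\label{lem:Tame}
The elements $(\lambda\cdot S)_{\lambda\in\Lambda}$ are free in $M_t$, and the family $(\bx_t)$ is tame.
\end{lem}

\begin{proof}
The strings of the elements of $\Lambda$ lie in the embedded tree $\cT\cup\Lambda([\nu,o]\cup[o,z])$. They end at distinct leaves, and the tree contains no other punctures. Any finitely many of them can be pushed apart, so Lemma \ref{lem:Frames} gives freeness.

Free centered self-adjoint elements satisfy $\|\sum y_i\|\leq\max\|y_i\|+2(\sum\|y_i\|_2^2)^{1/2}$ by \cite{Voi86}. Since $K^n$ is an average of $2^n$ distinct elements of $\Lambda$, we get $\|K^n\cdot S\|\leq3\pi\,2^{-n/2}$.
\end{proof}

\begin{lem}\label{lem:Continuity}
The family $(\bx_t)$ and the field $W$ satisfy Equation \eqref{eqn:Continuity}.
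\end{lem}

\begin{proof}
We may assume $P$ is a word in $S$ and the $a_l^{\pm1}$. Let $g\in\tG$ be the product of its group letters, and let $f_j$ be the product of the group letters before the $j$-th occurrence of $S$. If $g\notin N$, both sides of \eqref{eqn:Continuity} vanish. If $g\in N$, the second tensor factor multiplies both sides by the scalar $\tilde v(g)$, so we omit it. Then $\tau_t(P(\bx_t))$ is the value at the constant family $\bt=t$ of
$$
\varphi(\bt)=\tau\big(S_\bt(f_1)\cdots S_\bt(f_m)\rho_\bt(g)\big).
$$
This is a smooth function of finitely many $t_\gamma$, so the left hand side of \eqref{eqn:Continuity} is $\sum_{\gamma}\partial\varphi/\partial t_\gamma$. The group letters of $P$ trace out a closed path $\ell$, made of translates of the $p_l$.

Fix $\gamma_0\in\Gamma$ and a sequence $j_1,j_2,\dots$ in $\{1,2\}$. Consider the ray
$$
\omega=\gamma_0\big(\alpha_0\cup\alpha_{j_1}\cup g_{j_1}\alpha_{j_2}\cup g_{j_1}g_{j_2}\alpha_{j_3}\cup\cdots\big).
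$$
It is simple and proper, and it meets $\Gamma[o,z]$ only at its initial point $\gamma_0z$. We first express $\partial\varphi/\partial t_{\gamma_0}$ through the crossings of $\ell$ with $\omega$.

Choose a large disc $\Delta$ with no punctures on its boundary. We require its interior to contain $\ell$, the segments $[o,z]$ and $\overline{f_j}[o,z]$, and an initial part of $\omega$ which includes all crossings with $\ell$. Join the punctures in $\Delta$ to $\partial\Delta$ by disjoint simple arcs, which we call cuts. We take the cut at $\gamma_0z$ to be an initial part of $\omega$. We take all cuts transverse to $\ell$, and disjoint from the segments above except at their initial points.

The complement of the cuts in $\Delta$ is simply connected. Joining $o$ to the punctures within this complement gives a non-crossing set $(k'_\gamma)_{\gamma z\in\Delta}$. Put $S'_\gamma=S_\bt(k'_\gamma)$. A loop in $\Delta\setminus\Gamma z$ is the ordered product of the elements $(k'_\gamma r(k'_\gamma)^{-1})^{\pm1}$ over its signed crossings with the cuts. Hence the operator in the definition of $\varphi$ is obtained by walking along $\ell$, writing $\exp(\pm it_\gamma S'_\gamma)$ at each crossing with the cut at $\gamma z$, and writing $S'_{\overline{f_j}}$ at the $j$-th occurrence of $S$.

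By Lemma \ref{lem:Frames}, the joint distribution of the $S'_\gamma$ does not depend on $\bt$. So we only need to differentiate the explicit occurrences of $t_{\gamma_0}$. Each crossing $y$ of $\ell$ with $\omega$ contributes the trace of the same product with $\pm iS'_{\gamma_0}$ inserted at $y$.

Suppose $y$ lies on the part of $\ell$ coming from a letter $a_l$, say $P=P'a_lP''$. After a translation, $y$ is a crossing of $p_l$ with a ray of the same form as $\omega$. Let $k\in\tG$ be an element whose string follows $p_l$ to this crossing and then runs backwards along the ray to its puncture. Moving the inserted operator to the beginning of the letter, we see that the contribution of $y$ is
\begin{equation}\label{eqn:Insertion}
i\,\epsilon(y)\,\tau_t\big(P'\,(k\cdot S)\,a_lP''\big).
\end{equation}

Now choose the $j_n$ independently and uniformly at random, take expectations, and sum over $\gamma_0$. A crossing $y$ of $p_l$ with $\gamma\alpha_0$ lies on every ray from $\gamma z$, and we may take $k=k(y)$. Next, consider a crossing $y$ of $p_l$ with $\gamma\alpha_j$ for $j\in\{1,2\}$. For each positive word $\lambda$ of length $n\geq0$ in $g_1,g_2$, the ray from $\gamma\lambda^{-1}z$ uses the edge $\gamma\alpha_j$ with probability $2^{-n-1}$, and then $k=k(y)\lambda^{-1}$. No other rays use this edge. Thus $y$ contributes \eqref{eqn:Insertion} with $k\cdot S$ replaced by
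$$
\sum_\lambda 2^{-|\lambda|-1}\,k(y)\lambda^{-1}\cdot S=\tfrac12\,k(y)\cdot\sum_{n\geq0}K^n\cdot S.
$$
The series of traces converges absolutely, since the $\lambda^{-1}\cdot S$ are orthogonal and $\sum_\lambda4^{-|\lambda|}<\infty$. This justifies the rearrangement.

In total, the letter contributes $i\tau_t(P'h_la_lP'')$. A letter $a_l^{-1}$ traverses a translate of $p_l$ backwards, and in the same way it contributes $-i\tau_t(P'a_l^{-1}h_lP'')$. The sum over all letters is the right hand side of \eqref{eqn:Continuity}.
\end{proof}

Combining Theorem \ref{thm:Transport} with Lemmas \ref{lem:Endpoints}, \ref{lem:Tame} and \ref{lem:Continuity}, we obtain the following theorem.

\begin{thm}\label{thm:Puncture}
$Q*L(\Z)\cong L(\tG)$.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The isomorphism class of $L_\sigma(\Gamma)$}\label{sec:Absorb}

Let $M=Q*W^*(c)$, where $c$ is circular with $\tau(c^*c)=1$. Then $\|c\|=2$ and $W^*(c)\cong L(\F_2)$. Our goal in this section is to show that $Q\cong M$.

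\subsection{A cocycle associated to the tree}

We identify $\ell^2(\Gamma)$ with the $L^2$-space of the untwisted algebra $L(\Gamma)$, and we write $T(\gamma)$ for the Fourier coefficients of $T$.

\begin{lem}\label{lem:Cocycle}
There is a map $D$ from $\Gamma$ to the norm closure of $\R\Gamma$ in $L(\Gamma)$ such that $D(gh)=D(g)+gD(h)$, $\sup_g\|D(g)\|_2=\infty$, and
\begin{equation}\label{eqn:Cocycle}
D(\overline{a_l})=\overline{I_{l,1}}-\overline{I_{l,2}}+\overline{B_l}\Big(\sum_{n\geq0}K^n\Big)(g_1^{-1}-g_2^{-1}).
\end{equation}
\end{lem}

\begin{proof}
Consider the locally finite real $1$-chain $J=\sum_\lambda2^{-|\lambda|-1}\lambda(\alpha_1+\alpha_2)$, where $\lambda$ runs over the positive words in $g_1,g_2$. Its boundary is $-\nu$, so
$$
\zeta=(\alpha_1+g_1J)-(\alpha_2+g_2J)
$$
is a cycle. As $\bH$ is simply connected, there is a locally constant function $\psi$ on $\bH\setminus\cT$ whose increment along any path is the signed crossing number of that path with $\zeta$. Set
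$$
D(g)(\gamma)=\psi(\gamma^{-1}go)-\psi(\gamma^{-1}o).
$$
This satisfies the cocycle identity. The number $D(\overline{a_l})(\gamma)$ is the crossing number of $p_l$ with $\gamma\zeta$, which gives \eqref{eqn:Cocycle}. By Haagerup's inequality \cite{Haa79}, $\|K^n\|\leq(n+1)2^{-n/2}$ in $L(\Gamma)$, so the series converges in norm.

If $D$ were bounded in $\ell^2(\Gamma)$, it would be a coboundary. Then $\gamma\mapsto\psi(\gamma o)$ would be a constant plus an $\ell^2$-function. But $\cT$ divides $\Pi$ into four sectors, and each contains a half-plane, hence infinitely many points of $\Gamma o$. The values of $\psi$ on the two sectors adjacent to $[\nu,g_1n_1]$ differ by $1$, a contradiction.
\end{proof}

\begin{lem}\label{lem:Words}
There are $w_m\in\Gamma$ such that $\|D(w_m)\|_2\to\infty$ and $\|D(w_m)\|_4/\|D(w_m)\|_2$ is bounded.
\end{lem}

\begin{proof}
Let $\mu\in\R\Gamma$ be the uniform probability measure on a finite symmetric generating set. Since $\Gamma$ is non-amenable, $\|\mu\|<1$ in $L(\Gamma)$. Set
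$$
\xi=(1-\mu)^{-1}\sum_g\mu(g)D(g)\in L(\Gamma),\qquad D_0(g)=D(g)+g\xi-\xi.
$$
Then $D_0$ is a nonzero cocycle, $D-D_0$ is bounded in operator norm, and $\sum\mu(g)D_0(g)=0$.

Let $Y_m$ be the value of $D_0$ at the $m$-th step of the $\mu$-random walk. This is a martingale with increments bounded in operator norm, and $\bE\|Y_m\|_2^2=\kappa m$ for some $\kappa>0$. Expand $\tau((Y_{m+1}^*Y_{m+1})^2)$ in terms of $Y_m$ and the increment. The terms containing the increment exactly once have mean zero. Those containing it at least twice are $O(1+\|Y_m\|_2^2)$. Hence $\bE\|Y_m\|_4^4=O(m^2)$.

Since $\|Y_m\|_2\leq\|Y_m\|_4$, the Paley--Zygmund inequality shows that $\|Y_m\|_2^2\geq\kappa m/2$ with probability bounded away from zero. By Markov's inequality, some such outcome also has $\|Y_m\|_4^4=O(m^2)$. Let $w_m$ be the position of the walk for this outcome.
\end{proof}

\begin{nota}
Choose $E_m\in\R\Gamma$ with $\|E_m-D(w_m)\|\leq1$, and set
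$$
\kappa_m=\|D(w_m)\|_2^2,\qquad T_{g,m}=\kappa_m^{-1}D(g)E_m^*,\qquad T_m=T_{w_m,m}.
$$
By Lemma \ref{lem:Words} and H\"older's inequality, there is an $L\geq1$ such that
\begin{equation}\label{eqn:T}
\|T_m\|_2\leq L,\qquad T_m(1)\to1,\qquad \|T_{g,m}\|_2\to0\text{ for each fixed }g.
\end{equation}
\end{nota}

\subsection{Trace-preserving derivations}

We identify the closed spans of $QcQ$ and $Qc^*Q$ in $L^2(M)$ with two orthogonal copies of $L^2(Q)\otimes L^2(Q)$. For $T\in\ell^2(\Gamma)$ and $y$ in the linear span of $QcQ$ and $Qc^*Q$, we write $T\cdot y=\sum_\gamma T(\gamma)v_\gamma yv_\gamma^*$. The next lemma shows that this sum converges in norm.

\begin{lem}\label{lem:Norms}
Let $x,x'\in Q$, and let $y$ be $xcx'$ or $xc^*x'$. Then
$$
\|T\cdot y\|\leq2\|T\|_2\|x\|\|x'\|\quad\text{and}\quad\|T\cdot y\|_2\leq\|T\|_2\|x\|_4\|x'\|_4.
$$
\end{lem}

\begin{proof}
We may assume $T$ has finite support. In the Fock space model \cite{Shl99}, $c=\ell_1+\ell_2^*$ with $\ell_i^*a\ell_j=\delta_{i,j}\tau(a)$ for $a\in Q$. The Gram matrix of the vectors $v_\gamma x$ is at most $\|x\|^2$. So $A=\sum T(\gamma)v_\gamma x\ell_jx'v_\gamma^*$ satisfies $A^*A\leq\|T\|_2^2\|x\|^2\|x'\|^2$. The sums involving $\ell_j^*$ are adjoints of sums of this kind, and the first inequality follows.

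The Gram matrix of the vectors $v_\gamma x\otimes x'v_\gamma^*$ is the entrywise product of two Gram matrices, whose rows have $\ell^2$-norms $\|xx^*\|_2$ and $\|x'^*x'\|_2$. Its rows therefore have $\ell^1$-norm at most $\|x\|_4^2\|x'\|_4^2$. The second inequality follows from the Schur test.
\end{proof}

Let $Q_0$ be the linear span of the $v_\gamma$, and let $\cA\subset M$ be the algebraic free product of $Q_0$ and $\C\langle c,c^*\rangle$.

\begin{lem}\label{lem:Derivation}
Let $X=X^*$ lie in the linear span of $Q_0cQ_0$ and $Q_0c^*Q_0$, and let $q\in Q_0$. Define a $*$-derivation $\delta\colon\cA\to M$ by
$$
\delta(v_g)=i\,(D(g)\cdot X)\,v_g,\qquad\delta(c)=q.
$$
Suppose that $\tau(xq)=-\tau(\delta(x)c)$ for all $x\in Q_0$. Then there are automorphisms $(\theta_s)_{s\geq0}$ of $M$ such that $\theta_s(y)=y+\int_0^s\theta_r(\delta(y))\,dr$ for all $y\in\cA$.
\end{lem}

\begin{proof}
The cocycle identity shows that $\delta$ is well defined. Consider the tuple $(v_{\overline{a_1}},\dots,v_{\overline{a_d}},c)$. By \eqref{eqn:Cocycle}, the values of $\delta$ on this tuple are given by a field as in Definition \ref{defn:Field}, with $(g_1^{-1}-g_2^{-1})\cdot X$ in the role of $X$. Since $\|K^n\|_2=2^{-n/2}$, the tuple is tame by Lemma \ref{lem:Norms}. By Corollary \ref{cor:Flow}, it remains to show that $\tau\circ\delta=0$. The argument is the usual one for conjugate variables in a free product \cite{Voi98}.

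Let $P$ be a product of elements of $Q_0$ and letters $c,c^*$. Then $\delta(P)$ has two kinds of terms. In the first kind, a letter is replaced by $q$ or $q^*$. In the second, a new letter is inserted into one of the factors from $Q_0$. The trace of a term of the second kind is a sum over non-crossing pairings, each of which joins the new letter to an old one.

Fix an old letter $c$, and write $P=cP'$ after a cyclic rotation. If a new letter $c^*$ splits $P'$ as $P_1c^*P_2$, then the pairings which join these two letters contribute $\tau(P_1)\tau(P_2)$. So their total contribution is $(\tau\otimes\tau)(\partial P')$. Here $\partial\colon\cA\to L^2(M)\otimes L^2(M)$ is the derivation which vanishes on $c$ and $c^*$, and which sends $x\in Q_0$ to the $Qc^*Q$-component of $\delta(x)$. We claim that
$$
(\tau\otimes\tau)(\partial P')=-\tau(qP')\quad\text{for all }P'\in\cA.
$$
For $P'\in Q_0$, this is the hypothesis. Now let $P'$ be an alternating product of centered elements, at least one of which comes from $\C\langle c,c^*\rangle$. Then $\tau(qP')=0$. Also, in each term of $\partial P'$, one of the two tensor legs is orthogonal to $Q$, so the left hand side vanishes too. This proves the claim.

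Thus these pairings cancel the term in which the chosen letter is replaced by $q$. The same argument applies to an old letter $c^*$, using the adjoint of the hypothesis.
\end{proof}

\subsection{Absorbing the edges of a graph}

Projections $p_1,\dots,p_n\in Q$ with sum $1$ cut $c$ into the operators $p_icp_j$. As in \cite{BHP12}, we think of the $p_i$ as the weighted vertices of a graph and of the $p_icp_j$ as its edges. We will rotate the edge $pcp'$ into $pv_{w_m}p'\in Q$. The error in this rotation is measured by
$$
R_m(p,p')=p\Big(T_m\cdot\big(pcp'v_{w_m}^*-v_{w_m}p'c^*p\big)\Big)v_{w_m}p'-pcp'.
$$

\begin{lem}\label{lem:Edge}
Let $p,p'\in Q$ be projections, let $F\subset Q$ be finite, and let $\eta>0$. There is an automorphism $\Theta$ of $M$ such that $\|\Theta(x)-x\|_2<\eta$ for all $x\in F\cup\{c-pcp'\}$, and
$$
\dist(\Theta(pcp'),Q)<\liminf_m\|R_m(p,p')\|_2+\eta.
$$
\end{lem}

\begin{proof}
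We may assume $F\subset Q_0$, and it is enough to obtain errors $O(\eta)$ with constants depending only on $L$. Choose self-adjoint contractions $e,f\in Q_0$ with $\|e-p\|_4<\eta$ and $\|f-p'\|_4<\eta$. Write $w=w_m$, and set
$$
b=ecf,\qquad y=ev_wf,\qquad X=-i\kappa_m^{-1}E_m^*\cdot(bv_w^*-v_wb^*).
$$
Then $X$ is self-adjoint, and the derivation of Lemma \ref{lem:Derivation} satisfies
$$
\delta(v_g)=\big(T_{g,m}\cdot(bv_w^*-v_wb^*)\big)v_g.
$$
Below, errors are measured in $\|\cdot\|_2$, and $o(1)$ refers to $m\to\infty$ with $e,f$ fixed. By \eqref{eqn:T} and Lemma \ref{lem:Norms}, $\delta(x)=o(1)$ for each fixed $x\in Q_0$.

The condition on $q$ in Lemma \ref{lem:Derivation} reads
\begin{equation}\label{eqn:q}
\tau(v_gq)=\sum_\gamma T_{g,m}(\gamma)\,\tau(v_\gamma v_wf)\,\tau(ev_\gamma^*v_g)\quad\text{for all }g\in\Gamma.
\end{equation}
A term can be nonzero only if $\gamma=(wk)^{-1}$ and $g=\gamma h^{-1}$, with $k$ in the support of $f$ and $h$ in the support of $e$. The number of such pairs $(\gamma,g)$ is bounded independently of $m$. In particular, \eqref{eqn:q} defines an element $q\in Q_0$. For such a pair, the cocycle identity gives
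$$
\gamma^{-1}D(g)=-D(w)-wD(k)+D(h^{-1}),
$$
and hence
$$
T_{g,m}(\gamma)=\kappa_m^{-1}\langle\gamma^{-1}D(g),E_m\rangle=-1+O(\kappa_m^{-1/2}).
$$
By Parseval's identity, $\sum_\gamma\tau(v_\gamma v_wf)\tau(ev_\gamma^*v_g)=\tau(v_gy)$. Therefore $q=-y+o(1)$.

It follows that $\delta(b)=-eyf+o(1)$ and $\delta(y)=e\delta(v_w)f+o(1)$. We now replace $e,f$ by $p,p'$. The first inequality of Lemma \ref{lem:Norms} gives $\|\delta(v_w)\|\leq4L$, which controls the outer factors of $e\delta(v_w)f$. The second inequality controls the factors inside $\delta(v_w)$. Up to errors $O(\eta)+o(1)$, we obtain
$$
\delta(b)\approx-y,\qquad\delta(y)\approx b+R_m(p,p'),\qquad\delta(c-b)\approx0.
$$
Let $\theta_s$ be given by Lemma \ref{lem:Derivation}. Up to errors of the same size,
$$
\frac{d}{ds}\,\theta_s\big((\cos s)\,b+(\sin s)\,y\big)\approx(\sin s)\,\theta_s(R_m(p,p')).
$$
Integrating over $[0,\pi/2]$ gives $\|\theta_{\pi/2}(y)-b\|_2\leq\|R_m(p,p')\|_2+O(\eta)+o(1)$. We also have $\|\theta_{\pi/2}(x)-x\|_2\leq\frac\pi2\|\delta(x)\|_2$ for $x\in F\cup\{c-b\}$. Since $y\in Q$ and $\|b-pcp'\|_2\leq4\eta$, we may take $\Theta=\theta_{\pi/2}^{-1}$ for a suitable large $m$.
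\end{proof}

We now show that the total error over all edges is small when the vertices are small and suitably placed.

\begin{lem}\label{lem:Errors}
For every $\varepsilon>0$, there are projections $p_1,\dots,p_n\in Q$ with sum $1$ such that
$$
\sum_{i,j}\liminf_m\|R_m(p_i,p_j)\|_2^2<\varepsilon^2.
$$
\end{lem}

\begin{proof}
For a hyperbolic $a\in\Gamma$, let $\Gamma_a$ be the stabilizer of its axis. A nontrivial element of $\Gamma_a$ is a translation along the axis or a half-turn about a point on it. Hence $\Gamma_a\cap\Gamma_{a'}=\{1\}$ when the axes are disjoint. The elements $g_2^kg_1g_2^{-k}$ have pairwise disjoint axes. Since $\|T_m\|_2\leq L$, the pigeonhole principle gives one such element $a$ for which the restriction of $T_m$ to $\Gamma_a\setminus\{1\}$ has $\ell^2$-norm at most $\varepsilon/4$ for infinitely many $m$.

Fix such an $m$, and write $w=w_m$ and $T=T_m=T(1)1+T'+T''$, where $T'$ is supported on $\Gamma_a\setminus\{1\}$ and $T''$ is supported off $\Gamma_a$. Let $p_1,\dots,p_n$ be spectral projections of the Haar unitary $v_a$, each of trace $1/n$, with sum $1$. We will use that
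\begin{equation}\label{eqn:Malnormal}
\text{if }\gamma\notin\Gamma_a\text{ and }a^k\gamma a^l=\gamma,\text{ then }k=l=0.
\end{equation}
The $R_m(p_i,p_j)$ are mutually orthogonal, so it suffices to estimate their sum $R$.

Set $\cE(x)=\sum_ip_ixp_i$. The $QcQ$-component of $R$ is
$$
\sum_\gamma T(\gamma)\,\cE(v_\gamma)\otimes\cE(v_w^*v_\gamma^*v_w)-1\otimes1.
$$
The map $\cE$ is an $L^2$-contraction, and the vectors $v_w^*v_\gamma^*v_w$ are orthonormal. By \eqref{eqn:Malnormal}, $\|\cE(v_\gamma)\|_2^2=\sum_i\tau(p_i)^2=1/n$ for $\gamma\notin\Gamma_a$. So this component has norm at most
$$
|T(1)-1|+\|T'\|_2+n^{-1/2}\|T''\|_2.
$$

Set $P=\sum_ip_i\otimes p_i$, a projection of trace $1/n$ in $W^*(v_a)\overline{\otimes}W^*(v_a)$. The $Qc^*Q$-component of $R$ is
$$
-P\Big(\sum_\gamma T(\gamma)\,v_\gamma\otimes v_\gamma^*\Big)(v_w\otimes v_w)P.
$$
Let $\xi=\sum T''(\gamma)v_\gamma\otimes v_\gamma^*$. By \eqref{eqn:Malnormal}, $\langle(v_a^k\otimes v_a^l)\xi,\xi\rangle=0$ unless $k=l=0$. Hence $\|P\xi\|_2^2=\|T''\|_2^2/n$, and this component has norm at most
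$$
n^{-1/2}|T(1)|+\|T'\|_2+n^{-1/2}\|T''\|_2.
$$

Altogether, $\|R\|_2\leq|T_m(1)-1|+\varepsilon/2+3Ln^{-1/2}$ for infinitely many $m$. Since $T_m(1)\to1$, any $n$ with $3Ln^{-1/2}<\varepsilon/2$ will do.
\end{proof}

\begin{lem}\label{lem:Shrink}
Let $F\subset Q$ and $F'\subset M$ be finite, and let $\varepsilon>0$. There is an automorphism $\Theta$ of $M$ such that $\|\Theta(x)-x\|_2<\varepsilon$ for $x\in F$ and $\dist(\Theta(x),Q)<\varepsilon$ for $x\in F'$.
\end{lem}

\begin{proof}
Elements of $F'$ can be approximated by polynomials in $c$, $c^*$, and finitely many elements of $Q$, which we add to $F$. The conditional expectation $E_Q$ satisfies $\|E_Q(\Theta(c))\|\leq2$. So after decreasing $\varepsilon$, it suffices to treat $F'=\{c\}$.

Take $p_1,\dots,p_n$ from Lemma \ref{lem:Errors}. List the edges $p_icp_j$ as $c_1,\dots,c_{n^2}$, and let $\varepsilon_k$ be the corresponding values of $\liminf_m\|R_m(p_i,p_j)\|_2$. Then $\sum\varepsilon_k^2<\varepsilon^2$. Fix $\eta>0$. We choose $\Theta_1,\dots,\Theta_{n^2}$ in order, by applying Lemma \ref{lem:Edge} to the edge $c_k$ and the finite set
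$$
F\cup\{p_1,\dots,p_n\}\cup\{y_1,\dots,y_{k-1}\},\quad\text{where }y_l=E_Q(\Theta_l(c_l)).
$$
If $l\neq k$ and $c_l=p_icp_j$, then $c_l=p_i(c-c_k)p_j$, so $\|\Theta_k(c_l)-c_l\|_2\leq9\eta$.

Let $\Theta=\Theta_{n^2}\circ\cdots\circ\Theta_1$. It moves the $p_i$ and the elements of $F$ by at most $n^2\eta$. The automorphisms before $\Theta_k$ almost fix $c_k$, and those after $\Theta_k$ almost fix $y_k$. Thus
$$
\|\Theta(c_k)-y_k\|_2\leq\varepsilon_k+10n^2\eta.
$$
If $c_k=p_icp_j$, we also have $\|\Theta(c_k)-p_i\Theta(c)p_j\|_2\leq4n^2\eta$. Since $E_Q$ is $Q$-bimodular,
$$
\dist(\Theta(c),Q)^2=\sum_{i,j}\dist(p_i\Theta(c)p_j,Q)^2\leq\sum_k(\varepsilon_k+14n^2\eta)^2.
$$
Taking $\eta$ small finishes the proof.
\end{proof}

\subsection{Passing to the limit}

\begin{thm}\label{thm:Absorb}
$Q\cong Q*L(\F_2)$.
\end{thm}

\begin{proof}
Let $(x_l)$ and $(y_l)$ be $\|\cdot\|_2$-dense sequences in $Q$ and $M$ respectively. Using Lemma \ref{lem:Shrink}, we inductively choose automorphisms $\Theta_k$ of $M$ and increasing finite sets $F_k\subset Q$ with $x_k\in F_k$. Writing $\Psi_k=\Theta_1^{-1}\circ\cdots\circ\Theta_k^{-1}$, we require that
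\begin{itemize}
\item $\|\Theta_k(x)-x\|_2<2^{-k}$ for all $x\in F_k$, and
\item for each $l\leq k$, the element $\Psi_k^{-1}(y_l)=\Theta_k(\Psi_{k-1}^{-1}(y_l))$ is within $2^{-k}$ of $F_{k+1}$.
\end{itemize}
The first condition gives $\|\Psi_k(x)-\Psi_{k-1}(x)\|_2<2^{-k}$ for $x\in F_k$. So $\Psi_k$ converges pointwise on $Q$ to a trace-preserving embedding $\Psi\colon Q\to M$. Together with the second condition, it gives $\dist(y_l,\Psi(Q))\leq2^{1-k}$ for all $k\geq l$. Hence $\Psi$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
First suppose $\Gamma$ is cocompact. By Theorems \ref{thm:Absorb} and \ref{thm:Puncture},
$$
L_\sigma(\Gamma)\cong L_\sigma(\Gamma)*L(\Z)*L(\Z)\cong L(\tG*\Z).
$$
By \eqref{eqn:Punctured} and \cite{Dyk93}, the last algebra is $L(\F_s)$ with
$$
s=2g+1+\sum_{j=1}^k\Big(1-\frac1{m_j}\Big)=3-\chi(\Gamma).
$$
A second application of Theorem \ref{thm:Absorb} gives $L(\F_s)\cong L(\F_{s+2})$. By the alternative of \cite{Dyk94,Rad94}, all interpolated free group factors, including $L(\F_\infty)$, are then isomorphic, in agreement with \cite{Ope26}.

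If $\Gamma$ is not cocompact, it is a non-amenable free product of at most countably many cyclic groups. In this case $\sigma$ is a coboundary, and $L_\sigma(\Gamma)\cong L(\Gamma)$ is an interpolated free group factor by \cite{Dyk93}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{CDG17}

\bibitem[BHP12]{BHP12}
A. Brothier, M. Hartglass, and D. Penneys, \emph{Rigid $C^*$-tensor categories of bimodules over interpolated free group factors}, J. Math. Phys. \textbf{53} (2012).

\bibitem[CDG17]{CDG17}
G. C\'ebron, A. Dahlqvist, and F. Gabriel, \emph{The generalized master fields}, J. Geom. Phys. \textbf{119} (2017).

\bibitem[CL63]{CL63}
D. E. Cohen and R. C. Lyndon, \emph{Free bases for normal subgroups of free groups}, Trans. Amer. Math. Soc. \textbf{108} (1963).

\bibitem[DGS21]{DGS21}
Y. Dabrowski, A. Guionnet, and D. Shlyakhtenko, \emph{Free transport for convex potentials}, New Zealand J. Math. \textbf{52} (2021).

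\bibitem[Dyk93]{Dyk93}
K. Dykema, \emph{Free products of hyperfinite von Neumann algebras and free dimension}, Duke Math. J. \textbf{69} (1993).

\bibitem[Dyk94]{Dyk94}
K. Dykema, \emph{Interpolated free group factors}, Pacific J. Math. \textbf{163} (1994).

\bibitem[GJS10]{GJS10}
A. Guionnet, V. F. R. Jones, and D. Shlyakhtenko, \emph{Random matrices, free probability, planar algebras and subfactors}, Quanta of maths, Clay Math. Proc., vol.~11, Amer. Math. Soc., 2010.

\bibitem[GS14]{GS14}
A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. \textbf{197} (2014).

\bibitem[Haa79]{Haa79}
U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979).

\bibitem[HV95]{HV95}
P. de la Harpe and D. Voiculescu, \emph{A problem on the $II_1$-factors of Fuchsian groups}, Ast\'erisque \textbf{232} (1995).

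\bibitem[Hum85]{Hum85}
S. P. Humphries, \emph{On weakly distinguished bases and free generating sets of free groups}, Quart. J. Math. Oxford \textbf{36} (1985).

\bibitem[McC86]{McC86}
J. McCool, \emph{On basis-conjugating automorphisms of free groups}, Canad. J. Math. \textbf{38} (1986).

\bibitem[Ope26]{Ope26}
OpenAI, \emph{An isomorphism of the free group factors}, preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem[Pet09]{Pet09}
J. Peterson, \emph{$L^2$-rigidity in von Neumann algebras}, Invent. Math. \textbf{175} (2009).

\bibitem[Pop94]{Pop94}
S. Popa, \emph{Classification of amenable subfactors of type II}, Acta Math. \textbf{172} (1994).

\bibitem[R\u{a}d94]{Rad94}
F. R\u{a}dulescu, \emph{Random matrices, amalgamated free products and subfactors of the von Neumann algebra of a free group, of noninteger index}, Invent. Math. \textbf{115} (1994).

\bibitem[R\u{a}d98]{Rad98}
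F. R\u{a}dulescu, \emph{The $\Gamma$-equivariant form of the Berezin quantization of the upper half plane}, Mem. Amer. Math. Soc. \textbf{133} (1998).

\bibitem[Ser80]{Ser80}
J.-P. Serre, \emph{Trees}, Springer-Verlag, 1980.

\bibitem[Shl99]{Shl99}
D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. \textbf{166} (1999).

\bibitem[Shl26]{Shl26}
D. Shlyakhtenko, \emph{On the $II_1$ factors of Fuchsian groups}, 2026, \texttt{arXiv:2609.11074}.

\bibitem[Voi86]{Voi86}
D. Voiculescu, \emph{Addition of certain non-commuting random variables}, J. Funct. Anal. \textbf{66} (1986).

\bibitem[Voi98]{Voi98}
D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory V}, Invent. Math. \textbf{132} (1998).

\bibitem[Voi02]{Voi02}
D. Voiculescu, \emph{Cyclomorphy}, Int. Math. Res. Not. (2002), no.~6.

\end{thebibliography}
\end{document}
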